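\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{latexsym}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{corol}[equation]{Corollary}

\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bF}{\mathbf{F}}

\title{Eigenfunctions of closed hyperbolic surfaces: common nodal curves and overdetermined systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract:}
We solve, for all closed hyperbolic surfaces, the problem of Bourgain and Rudnick of finding the curves on which infinitely many Laplace eigenfunctions vanish. We prove that if just two linearly independent eigenfunctions vanish on a smooth arc, then the arc lies on a closed geodesic, and the lifts of both eigenfunctions are odd under reflection in any lift of that geodesic. We also prove that linearly independent non-constant eigenfunctions are algebraically independent. Finally, we apply these results to the overdetermined systems associated with the elementary symmetric functions of the eigenvalues, and we show that a hyperbolic metric is never critical in its conformal class.
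\\

\noindent
{\bf Keywords:} hyperbolic surfaces; nodal sets; holomorphic extension; multiple eigenvalues; overdetermined systems.

\vspace{6pt}
\noindent
{\bf 2020 Mathematics Subject Classification:} 58J50; 35B05; 11F72; 35N10.

\section{Introduction}

Let $M$ be a closed hyperbolic surface ({\it i.e.}, a compact connected oriented surface without boundary, of curvature $-1$). The equation
\begin{equation}\label{classic}
-\Delta u=\lambda u,\quad {\rm in}\ M,
\end{equation}
has non-trivial solutions for a sequence of eigenvalues
$$
0=\lambda_0<\lambda_1\le\lambda_2\le\dots
$$
tending to infinity. In this paper we determine the curves of $M$ which lie in the nodal sets of several linearly independent eigenfunctions.

The obvious examples come from symmetry. If $M$ has an isometric reflection, then infinitely many eigenfunctions are odd, and all of them vanish on the fixed geodesics. Bourgain and Rudnick~\cite{boru} raised the problem of finding all curves which are {\it persistent}, in the sense that eigenfunctions with arbitrarily large eigenvalues vanish on them. They solved it for the standard flat two-dimensional torus, where such a curve must be a segment of a closed geodesic. The problem is the first obstacle met in counting the intersections of nodal lines with a fixed curve.

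For hyperbolic surfaces, the results known to us concern either special curves or almost all eigenfunctions. Jung~\cite{jung} treated geodesic circles and, in the non-compact case, closed horocycles. Ghosh, Reznikov and Sarnak~\cite{grs} proved lower bounds for the restrictions of Maass forms to particular curves on the modular surface. Toth and Zelditch~\cite{toze1,toze2} considered curves satisfying an asymmetry condition with respect to the geodesic flow; their results confine the eigenfunctions vanishing on such a curve to a subsequence of density zero, which might still be infinite.

Here we give a complete answer, with no assumptions on the curve, on the eigenvalues, or on the closed surface. Two linearly independent eigenfunctions have only finitely many common zeros outside the closed geodesics across which both are odd, see Theorem~\ref{main}. Thus the number of linearly independent eigenfunctions vanishing on a given arc is $0$, $1$ or $\infty$, and the last case is always due to reflections, see Corollary~\ref{pers}.

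In Section~4 we follow the paper of Lamberti~\cite{lam} on a Steklov-type problem, which builds on Lamberti and Lanza de Cristoforis~\cite{lala}. There, a cluster of colliding eigenvalues is replaced by its elementary symmetric functions. These are analytic, and their critical points are described by overdetermined systems involving a whole eigenspace. We apply this scheme to perturbations of the mass of $M$. A mass placed on a curve $\Sigma$ leads to the condition $\sum_lu_l^2=0$ on $\Sigma$, which is the nodal problem above. A mass spread over $M$ leads to $\sum_lu_l^2={\rm const}$. Theorem~\ref{ov} settles both systems, the second by means of the algebraic independence of the eigenfunctions (Theorem~\ref{alg}). Symmetric functions also appear, for colliding zeros, in Lemma~\ref{limit}.

The main tool is the holomorphic extension of the eigenfunctions to the bidisc, the growth of which was studied by Bernstein and Reznikov~\cite{bere}. A common nodal arc extends to a complex curve, and we follow this curve to infinity, where the variables separate. The boundary functions $A_\xi$ which appear there are analogous to the periodic functions attached to a cusp by Lewis and Zagier~\cite{leza}. The passage from periods to cross-ratios in Lemma~\ref{periods} is an idea of Otal~\cite{otal}.

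\section{Notation and preliminaries}

We equip the unit disc $\D$ with the metric $4|dz|^2/(1-|z|^2)^2$ and denote the corresponding distance by $d$. Thus $\Delta=(1-|z|^2)^2\partial_z\partial_{\bar z}$. We write $M=\Gamma\backslash\D$ and identify functions on $M$ with $\Gamma$-invariant functions on $\D$. Eigenfunctions are real-valued, and $\cE$ is the space of finite complex linear combinations of non-constant eigenfunctions of $M$. The letter $C$ denotes constants which may change from line to line.

The attracting and repelling fixed points of a hyperbolic element $\gamma\in\Gamma$ are denoted by $\gamma^+$ and $\gamma^-$. We use the following standard facts freely. Every $\Gamma$-orbit in $\partial\D$ is dense, and the pairs $(\gamma^-,\gamma^+)$ are dense in $\partial\D\times\partial\D$. If $g_n\in\Gamma$, $g_n0\to\xi\in\partial\D$ and $g_n^{-1}0\to\eta\in\partial\D$, then $g_n\to\xi$ uniformly on compact subsets of $\overline\D\setminus\{\eta\}$. A holomorphic or antiholomorphic function on a connected open subset of $\D$, which extends continuously to a free boundary arc in $\partial\D$ and is constant there, is constant.

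Every solution of $-\Delta u=\lambda u$ in $\D$ has the form $u(z)=U(z,z)$ for a unique function $U(z,\zeta)$ on $\D^2$, holomorphic in $z$ and antiholomorphic in $\zeta$ (see, {\it e.g.}, Kr\"otz~\cite[Thm.~7.1]{kro}). Analytic subsets of $\D^2$ are always understood with respect to the coordinates $(z,\bar\zeta)$; we refer to Chirka~\cite{chi} for their basic properties. If $u$ is an eigenfunction of $M$, uniqueness of the extension gives
\begin{equation}\label{eq}
(1-z\bar\zeta)^2\partial_z\partial_{\bar\zeta}U=-\lambda U,
\end{equation}
as well as $U(\zeta,z)=\overline{U(z,\zeta)}$ and $U(\gamma z,\gamma\zeta)=U(z,\zeta)$ for all $\gamma\in\Gamma$. We define $U$ for all $u\in\cE$ by linearity, and we set
\begin{eqnarray*}
A_\zeta(z)&=&U(z,\zeta)-U(0,\zeta),\\
K(z,\zeta)&=&U(z,\zeta)-U(0,\zeta)-U(z,0)+U(0,0).
\end{eqnarray*}

\begin{lem}\label{ext}
Let $u\in\cE$. Then $K$ extends continuously to $\overline\D^2\setminus\{(\xi,\xi):\xi\in\partial\D\}$. The function $A_\zeta(z)$ and all its derivatives in $z$ extend continuously to $(z,\zeta)\in\D\times\overline\D$. Moreover,
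\begin{equation}\label{lip}
|U(z,\zeta)-U(z',\zeta')|\le C\big(d(z,z')+d(\zeta,\zeta')\big)
\end{equation}
for all $z,z',\zeta,\zeta'\in\D$.
\end{lem}

{\bf Proof.} We may assume that $u$ is an eigenfunction. Integrating (\ref{eq}) we get
\begin{equation}\label{int}
K(z,\zeta)=-\lambda z\bar\zeta\int_0^1\!\!\int_0^1\frac{U(pz,q\zeta)}{(1-pqz\bar\zeta)^2}\,dp\,dq .
\end{equation}
The quantity $m(T)=\sup\{|U(z,\zeta)|:d(z,\zeta)\le T\}$ is finite because $M$ is compact. Let $1\le d(z,\zeta)\le T+1$. Composing $u$ with an orientation-preserving isometry affects neither $m$ nor the validity of (\ref{int}). Hence we may estimate $U(z,\zeta)$ assuming that $z<0\le\zeta$ and $d(z,0)=1$. The denominator in (\ref{int}) is then at least $1$, and the substitution $q\zeta=\tanh(t/2)$ yields
\begin{equation}\label{gron}
m(T+1)\le m(T)+2m(1)+C\int_0^Tm(t+1)e^{-t}dt .
\end{equation}
Splitting the integral at a point $T_0$ with $Ce^{-T_0}\le1/3$, we find $m(T+1)\le\frac32m(T)+C'$. Thus $m(T)=O((3/2)^T)$, so the integral in (\ref{gron}) is bounded. Using (\ref{gron}) again we obtain $m(T)\le C(1+T)$.

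It follows that $|U(pz,q\zeta)|\le C(1+d(0,p)+d(0,q))$ for all $z,\zeta\in\overline\D$, and this bound is integrable in $(p,q)$. Since $|1-pqz\bar\zeta|\ge|1-z\bar\zeta|/2$, the statement on $K$ follows by dominated convergence. The statement on $A_\zeta(z)=K(z,\zeta)+U(z,0)-U(0,0)$ then follows from Cauchy's formula. In particular, the $\Gamma$-invariant function $(1-|z|^2)|\partial_zU(z,\zeta)|$ is bounded for $z$ in a compact set and $\zeta\in\D$, hence everywhere. The same holds with the variables exchanged, which proves (\ref{lip}).\hfill $\Box$\\

By continuity, for all $\xi\in\partial\D$ and $\gamma\in\Gamma$ we have
\begin{equation}\label{equiv}
A_{\gamma\xi}(\gamma z)-A_{\gamma\xi}(\gamma z')=A_\xi(z)-A_\xi(z').
\end{equation}
Next we set $P(g)=U(0,g0)-U(0,0)$ for $g\in\Gamma$. The invariance of $U$ gives
\begin{equation}\label{cocycle}
P(gh)=P(g)+P(h)+K(g^{-1}0,h0).
\end{equation}
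Taking $g=\gamma$ hyperbolic and $h=\gamma^n$, we see that the {\it period}
\begin{equation}\label{per}
c_u(\gamma)=\lim_{n\to\infty}\frac{P(\gamma^n)}{n}=P(\gamma)+K(\gamma^{-1}0,\gamma^+)
\end{equation}
exists. It is linear in $u$. By (\ref{lip}) it depends only on the conjugacy class of $\gamma$, and
\begin{equation}\label{per2}
c_u(\gamma)=\lim_{n\to\infty}\frac{U(z_n,\alpha\gamma^n0)}{n}
\end{equation}
whenever $\alpha\in\Gamma$ and $z_n$ stays in a compact subset of $\D$.

\begin{lem}\label{periods}
If $u\in\cE$ and $c_u(\gamma)=0$ for all hyperbolic $\gamma\in\Gamma$, then $u=0$.
\end{lem}

{\bf Proof.} Fix open arcs $I,J\subset\partial\D$ with disjoint closures. Let $\gamma,\delta\in\Gamma$ be hyperbolic, with $\gamma^-,\delta^-\in I$ and $\gamma^+,\delta^+\in J$. For large $n$ the element $g_n=\gamma^n\delta^n$ is hyperbolic, and $g_n^+\to\gamma^+$, $g_n^{-1}0\to\delta^-$. By (\ref{per}), $P(g)=-K(g^{-1}0,g^+)$ for every hyperbolic $g$. We insert this in (\ref{cocycle}) with $g=\gamma^n$, $h=\delta^n$, and let $n\to\infty$. The result is
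$$
K(\gamma^-,\gamma^+)-K(\gamma^-,\delta^+)=K(\delta^-,\gamma^+)-K(\delta^-,\delta^+).
$$
By density, for all $\eta,\eta'\in J$ the holomorphic function $K(\cdot,\eta)-K(\cdot,\eta')$ is constant on $I$. It vanishes at $0$, so it vanishes identically. Thus for each $z\in\D$ the antiholomorphic function $K(z,\cdot)$ is constant on $J$, and in the same way it vanishes identically. Hence $\partial_z\partial_{\bar\zeta}U=0$, so $\Delta u=0$ and $u=0$.\hfill $\Box$\\

\begin{lem}\label{bdry}
Let $u\in\cE\setminus\{0\}$ and $\xi\in\partial\D$.
\begin{itemize}
\item[(i)] The holomorphic function $A_\xi$ is not constant.
\item[(ii)] If $z:[0,1)\to\D$ is continuous and $A_\xi(z(t))$ has a finite limit as $t\to1$, then $z(t)$ has a limit in $\D$.
\item[(iii)] Let $u$ be an eigenfunction, let $\sigma$ be an orientation-reversing isometry of $\D$, and let $\eta=\sigma^{-1}\xi$. If $A_\xi(\sigma\zeta)+\overline{A_\eta(\zeta)}$ does not depend on $\zeta$, then $u\circ\sigma=-u$.
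\end{itemize}
\end{lem}

{\bf Proof.} (i) If $A_\xi'=0$, then $A_\omega'=0$ for all $\omega\in\partial\D$, by (\ref{equiv}) and density. Since $A'_\zeta(z)=\partial_zU(z,\zeta)$ is antiholomorphic in $\zeta$, we get $\partial_zU=0$. Hence $\Delta u=0$, a contradiction.

(ii) Otherwise $z(t)$ fails the Cauchy condition for $d$. Then there are $r>0$ and subarcs with endpoints $p_n,q_n$ such that $d(p_n,q_n)\ge r$ and the oscillation of $A_\xi$ on the $n$-th subarc tends to zero. Passing to a subsequence, we find $\gamma_n\in\Gamma$ with $\gamma_np_n\to p\in\D$ and $\gamma_n\xi\to\omega$. By (\ref{equiv}), $A_\omega$ takes the value $A_\omega(p)$ on every circle with centre $p$ and radius less than $r$. This contradicts (i).

(iii) The function $v=u+u\circ\sigma^{-1}$ is a bounded real solution of $-\Delta v=\lambda v$ in $\D$. Its extension
$$
V(z,\zeta)=U(z,\zeta)+\overline{U(\sigma^{-1}z,\sigma^{-1}\zeta)}
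$$
satisfies (\ref{lip}), and by assumption $V(z,\zeta)-V(z',\zeta)\to0$ as $\zeta\to\xi$.

We pass to the upper half-plane, with $\xi=\infty$. Let $\chi$ be a function on $\R$ with Fourier transform in $C_c^\infty(0,\infty)$, and let $v_\chi(z)=\int v(z-t)\chi(t)dt$. The extension of $v_\chi$ is $V_\chi(z,\zeta)=\int V(z-t,\zeta-t)\chi(t)dt$. By (\ref{lip}) and dominated convergence,
\begin{equation}\label{tozero}
V_\chi(z,iR)-V_\chi(z',iR)\to0\quad{\rm as}\ R\to\infty .
\end{equation}
For frequencies $k>0$, the Fourier transform of $v(x+iy)$ in $x$ solves $\partial_y^2\hat v=(k^2-\lambda/y^2)\hat v$. Write $\lambda=s(1-s)$. The decaying solution of this equation is $e^{-ky}w(ky)$, where $w(t)$ is $(2t/\pi)^{1/2}e^t$ times the Macdonald function of order $s-1/2$. The function $w$ is holomorphic in ${\rm Re}\,t>0$ and tends to $1$ as $t\to\infty$ there. The Wronskian of $\hat v$ with this solution is a distribution in $k>0$ independent of $y$. Letting $y\to\infty$ we see that it vanishes, since $v$ and $y\partial_yv$ are bounded. Hence there is a distribution $f$ with compact support in $(0,\infty)$ such that
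$$
V_\chi(z,\zeta)=\Big\langle f(k),\ e^{ikz}\,w\Big(k\,\frac{z-\bar\zeta}{2i}\Big)\Big\rangle ;
$$
indeed both sides agree for $z=\zeta$. For $\zeta=iR$ and $R\to\infty$, the last factor tends to $1$ in $C^\infty(0,\infty)$ by Cauchy's estimates. By (\ref{tozero}), $\langle f(k),e^{ikz}\rangle$ is then constant, so $f=0$.

Thus $\hat v=0$ for $k>0$, and also for $k<0$ because $v$ is real. Being bounded, $v$ depends only on $y$. Since $\lambda>0$, the equation $y^2v''+\lambda v=0$ has no non-zero bounded solution on $(0,\infty)$. Hence $v=0$.\hfill $\Box$

\section{Common nodal curves}

We say that a geodesic line of $\D$ is a {\it mirror} of $u$ if $u\circ\tau=-u$, where $\tau$ is the reflection in that line. Our main result covers all common level sets.

\begin{thm}\label{main}
Let $M$ be a closed hyperbolic surface and let $u_1,u_2$ be linearly independent non-constant eigenfunctions, with equal or different eigenvalues. Let $a=(a_1,a_2)\in\R^2$ and
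$$
Z=\{p\in M:\ u_1(p)=a_1,\ u_2(p)=a_2\}.
$$
If $a\ne0$, then $Z$ is finite. If $a=0$, then $Z$ is the union of a finite set and of finitely many closed geodesics (possibly none), the lifts of which are mirrors of both $u_1$ and $u_2$.
\end{thm}

\begin{corol}\label{pers}
Let $S$ be a non-empty subset of $M$ without isolated points, for instance an arc. The following statements are equivalent.
\begin{itemize}
\item[(i)] Two linearly independent eigenfunctions vanish on $S$.
\item[(ii)] Infinitely many linearly independent eigenfunctions vanish on $S$.
\item[(iii)] There are a discrete group $\hat\Gamma\supset\Gamma$ of isometries of $\D$ and a homomorphism $\epsilon:\hat\Gamma\to\{\pm1\}$, trivial on $\Gamma$, such that every point of $\D$ lying over $S$ is fixed by a reflection $\tau\in\hat\Gamma$ with $\epsilon(\tau)=-1$.
\end{itemize}
\end{corol}

\begin{rem}
The reflections in (iii) act on $\D$ and are not required to descend to $M$. We also note that Theorem~\ref{main} fails on the round sphere. There the spherical harmonics $P_l^k(\cos\theta)\cos k\varphi$ and $P_l^k(\cos\theta)\sin k\varphi$, with $1\le k\le l-2$, share nodal parallels which are not geodesics.
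\end{rem}

We prepare the proof with four lemmas. Let $\mu_1,\mu_2>0$ be the eigenvalues of $u_1,u_2$. We write $\bU=(U_1,U_2)$, $\bA_\zeta=(A_{1,\zeta},A_{2,\zeta})$ and $\bK=(K_1,K_2)$. A point $\xi\in\partial\D$ is called {\it regular} if $\bA'_\xi(z)\ne0$ for all $z\in\D$.

\begin{lem}\label{regular}
There exists a regular point.
\end{lem}

{\bf Proof.} Assume the contrary. By Lemma~\ref{bdry} (i), for every $\xi\in\partial\D$ there are $z\in\D$, $k\ge1$ and $j\in\{1,2\}$ such that
\begin{equation}\label{order}
\bA_\xi'(z)=\dots=\bA_\xi^{(k)}(z)=0,\qquad A_{j,\xi}^{(k+1)}(z)\ne0 .
\end{equation}
Near such a point $(z,\xi)$, Rouch\'e's Theorem shows that the solutions of $A_{j,\zeta}^{(k)}(z)=0$ form a graph $z=z(\zeta)$, $\zeta\in N$, along which $A^{(k+1)}_{j,\zeta}\neq0$. Here $N$ is the intersection of $\overline\D$ with a small open disc centred at $\xi$. The function $z(\zeta)$ is continuous in $N$ and antiholomorphic in $N\cap\D$.

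For each $k$ and $j$, countably many of these graphs cover the points satisfying (\ref{order}). By Baire's Theorem, on one of the graphs (\ref{order}) holds for all $\xi$ in an arc of $N\cap\partial\D$. Consequently $\bA^{(i)}_\zeta(z(\zeta))=0$ for all $\zeta\in N$ and $1\le i\le k$. We may assume that $j=1$.

Differentiating the identity $\partial_z\bU(z(\zeta),\zeta)=0$ and using (\ref{eq}), we get
$$
A''_{l,\zeta}(z(\zeta))\,\partial_{\bar\zeta}z(\zeta)=\frac{\mu_lU_l(z(\zeta),\zeta)}{(1-z(\zeta)\bar\zeta)^2},\qquad l=1,2 .
$$
Hence
\begin{equation}\label{ratio}
\mu_2U_2(z(\zeta),\zeta)=q(\zeta)\,\mu_1U_1(z(\zeta),\zeta),\quad {\rm for\ all}\ \zeta\in N\cap\D,
\end{equation}
where $q(\zeta)=A''_{2,\zeta}(z(\zeta))/A''_{1,\zeta}(z(\zeta))$ if $k=1$, and $q=0$ if $k\ge2$. In both cases $q$ is continuous in $N$.

Let $\gamma\in\Gamma$ be hyperbolic and let $\alpha\in\Gamma$ satisfy $\alpha\gamma^+\in N$. We put $\zeta=\alpha\gamma^n0$ in (\ref{ratio}) and divide by $n$. By (\ref{per2}),
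$$
\mu_2c_{u_2}(\gamma)=q(\alpha\gamma^+)\,\mu_1c_{u_1}(\gamma).
$$
Now we let $\alpha\gamma^+$ tend to a point $\xi_0\in N\cap\partial\D$, fixed independently of $\gamma$. It follows that all periods of $\mu_2u_2-q(\xi_0)\mu_1u_1$ vanish. By Lemma~\ref{periods}, this contradicts the linear independence of $u_1,u_2$.\hfill $\Box$\\

In the next three lemmas, $\cC$ is an irreducible analytic curve, closed in $\D^2$, on which $\bU=a$. For $\alpha,\beta\in\Gamma$ and $\cD\subset\D^2$ we set
$$
\cD^{\alpha,\beta}=\{(z,\zeta):\ (\alpha z,\beta\zeta)\in\cD\}.
$$
Recall that the closed subsets of $\D^2$ form a compact metrizable space with respect to Kuratowski (local Hausdorff) convergence.

\begin{defn}\label{deflim}
A limit of $\cC$ is a triple $(\cD,\xi,\eta)$, with $\cD\ne\emptyset$ and $\xi,\eta\in\partial\D$, for which there exist $\alpha_n,\beta_n\in\Gamma$ such that
$$
\cC_n:=\cC^{\alpha_n,\beta_n}\to\cD,\qquad g_n0\to\xi,\qquad g_n^{-1}0\to\eta,
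$$
where $g_n=\alpha_n^{-1}\beta_n$.
\end{defn}

If $(\cD,\xi,\eta)$ is a limit of $\cC$, then so is $(\cD^{\alpha,\beta},\alpha^{-1}\xi,\beta^{-1}\eta)$ for all $\alpha,\beta\in\Gamma$. Moreover, if a sequence of limits of $\cC$ converges to a triple with non-empty first entry, then that triple is a limit of $\cC$, by a diagonal argument.

\begin{lem}\label{limit}
The curve $\cC$ has a limit. For every limit $(\cD,\xi,\eta)$ there is $b\in\C^2$ such that, locally uniformly in $\D^2$,
\begin{equation}\label{split}
\bU(z,g_n\zeta)-a\ \to\ \bF(z,\zeta):=b+\bA_\xi(z)+\overline{\bA_\eta(\zeta)} .
\end{equation}
Furthermore, $\cD$ is an analytic set of pure dimension one on which $\bF=0$.
\end{lem}

{\bf Proof.} The function
$$
2\log\cosh\frac{d(z,\zeta)}2=\log\frac{|1-z\bar\zeta|^2}{(1-|z|^2)(1-|\zeta|^2)}
$$
is $\Gamma$-invariant and strictly plurisubharmonic in $(z,\bar\zeta)$. The set $\bigcup_{\gamma\in\Gamma}\cC^{\gamma,\gamma}$ is a closed analytic curve, since it is a union of irreducible components of $\{U_1=a_1\}$. If $d$ were bounded on $\cC$, this curve would be compact modulo $\Gamma$, and the above function would attain a maximum on it. This is impossible. Hence there are $(z_n,\zeta_n)\in\cC$ with $d(z_n,\zeta_n)\to\infty$. Choosing $\alpha_n,\beta_n$ so that $\alpha_n^{-1}z_n$ and $\beta_n^{-1}\zeta_n$ stay in a compact set, and passing to a subsequence, we obtain a limit.

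For any limit we have
$$
\bU(z,g_n\zeta)=\bU(0,g_n0)+\bA_{g_n\zeta}(z)+\overline{\bA_{g_n^{-1}0}(\zeta)} .
$$
The last two terms converge locally uniformly by Lemma~\ref{ext}. The left-hand side equals $a$ on $\cC_n$, and $\cD\ne\emptyset$, so the constants $\bU(0,g_n0)$ converge too. This proves (\ref{split}), and shows that $\bF=0$ on $\cD$.

Let $(z_0,\zeta_0)\in\cD$. By Lemma~\ref{bdry} (i) there are small discs $B\ni z_0$ and $B'\ni\zeta_0$ such that $F_1\ne0$ on $\partial B\times\overline{B'}$. For large $n$, the set $\cC_n\cap(B\times B')$ is therefore a branched covering of $B'$. Its degree is at least one and at most the number of zeros of $F_1(\cdot,\zeta_0)$ in $B$, counted with multiplicity. The points of a fibre may collide, but their elementary symmetric functions are antiholomorphic in $B'$ and uniformly bounded. Along a subsequence the degree is constant and these functions converge locally uniformly. Thus $\cD\cap(B\times B')$ is the zero set of a monic polynomial in $z$ of positive degree, with coefficients antiholomorphic in $\zeta$.\hfill $\Box$\\

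By the graph of a map $\phi$ we mean the set of the points $(\phi(\zeta),\zeta)$.

\begin{lem}\label{isom}
There are a limit $(\cD,\xi,\eta)$ of $\cC$ and an orientation-reversing isometry $\sigma$ of $\D$ such that $\cD$ contains the graph of $\sigma$ and $\sigma\eta=\xi$. Moreover, $u_j\circ\sigma=-u_j$ for $j=1,2$.
\end{lem}

{\bf Proof.} We begin with two observations on a limit $(\cD,\xi,\eta)$.

(a) {\it If $\xi$ is regular, then near each of its points $\cD$ coincides with the graph of an antiholomorphic map $\phi:\D\to\D$, and the whole graph of $\phi$ lies in $\cD$.} Indeed, at each point of $\cD$ we have $\partial_zF_j\ne0$ for some $j$, so the zero set of $F_j$ is locally a graph. By Lemma~\ref{limit}, $\cD$ coincides locally with this graph. Let $\zeta:[0,1]\to\D$ be a path, and suppose that the local function has been continued along $\zeta(t)$, $t<1$, with values $z(t)$. Then $\bA_\xi(z(t))=-b-\overline{\bA_\eta(\zeta(t))}$ converges as $t\to1$. By Lemma~\ref{bdry} (ii), $(z(t),\zeta(t))$ converges to a point of $\cD$, so the continuation extends to $t=1$. The claim follows by the Monodromy Theorem. If $\eta$ is regular, the same statement holds with $z$ and $\zeta$ exchanged.

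(b) {\it Suppose that $\cD$ contains the graph of an antiholomorphic map $\phi:\D\to\D$, and let $\beta_n\in\Gamma$ be arbitrary. Then there are $\alpha_n\in\Gamma$ such that, along a subsequence, $\alpha_n^{-1}\circ\phi\circ\beta_n$ converges to an antiholomorphic map $\phi_*:\D\to\D$, and $(\cD^{\alpha_n,\beta_n},\alpha_n^{-1}\xi,\beta_n^{-1}\eta)$ converges to a limit of $\cC$ containing the graph of $\phi_*$.} It suffices to keep $\alpha_n^{-1}\phi(\beta_n0)$ in a compact set and to apply Montel's Theorem.

Let $\omega$ be a regular point, and start from any limit. Choose $\alpha_n$ with $\alpha_n^{-1}\xi\to\omega$. The projection of $\cD$ on the $z$-disc is onto. Indeed, this projection is locally a finite branched covering, because $\cD$ is a curve and $A_{1,\eta}$ is not constant; hence paths can be lifted locally, and by Lemma~\ref{bdry} (ii), applied to $A_{1,\eta}$, a lift defined on a half-open interval extends to its endpoint. We can therefore choose $\zeta_n$ with $(\alpha_n0,\zeta_n)\in\cD$, and $\beta_n$ such that $\beta_n^{-1}\zeta_n$ stays in a compact set. A subsequence of $(\cD^{\alpha_n,\beta_n},\alpha_n^{-1}\xi,\beta_n^{-1}\eta)$ converges to a limit of $\cC$ with second entry $\omega$. By (a), this limit contains the graph of a map $\phi:\D\to\D$.

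We rename this limit $(\cD,\xi,\eta)$ and apply (b) with $\beta_n^{-1}\eta\to\omega$. The new limit contains the graph of $\phi_*$ and its third entry is regular. By (a), near the point $(\phi_*(0),0)$ it is described by an equation $\zeta=\psi(z)$, with $\psi:\D\to\D$ antiholomorphic. Thus $\psi\circ\phi_*$ is the identity near $0$, hence in $\D$. Then $\phi_*\circ\psi$ is the identity on the open set $\phi_*(\D)$, hence in $\D$. So $\phi_*$ is an orientation-reversing isometry.

We rename the limit once more and apply (b) to $\phi_*$, with $\beta_n0$ tending to a point of $\partial\D\setminus\{\eta,\phi_*^{-1}\xi\}$. Then $|\beta_n^{-1}\eta-\beta_n^{-1}\phi_*^{-1}\xi|\to0$. The isometries $\alpha_n^{-1}\phi_*\beta_n$ map $\beta_n^{-1}\phi_*^{-1}\xi$ to $\alpha_n^{-1}\xi$, and they converge uniformly on $\overline\D$ to an isometry $\sigma$. Hence the resulting limit satisfies $\sigma\eta=\xi$. Since $\bF(\sigma\zeta,\zeta)=0$, the last statement follows from Lemma~\ref{bdry} (iii).\hfill $\Box$\\

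It remains to pass from the limit back to the curve itself.

\begin{lem}\label{rigid}
The curve $\cC$ is the graph of an orientation-reversing isometry $\tau$ such that $u_j\circ\tau=-u_j$ for $j=1,2$.
\end{lem}

{\bf Proof.} Let $(\cD,\xi,\eta)$ and $\sigma$ be as in Lemma~\ref{isom}, and let $\alpha_n,\beta_n,g_n,\cC_n$ be as in Definition~\ref{deflim}. We prove that $\cC_n$ is the graph of $\sigma$ for large $n$. The lemma then holds with $\tau=\alpha_n\sigma\beta_n^{-1}$.

Fix a non-degenerate closed arc $I\subset\partial\D\setminus\{\eta\}$. Let $\Omega_0$ be the union of the geodesic rays from $0$ to the points of $I$, and let $\Omega=\{\zeta:d(\zeta,\Omega_0)<3\}$. The closure $\overline\Omega$ in $\overline\D$ does not contain $\eta$. Hence $g_n\zeta\to\xi$ uniformly on $\overline\Omega$, while $\sigma\zeta$ stays away from $\xi$. In particular
\begin{equation}\label{far}
\inf_{\zeta\in\Omega}d(\sigma\zeta,g_n\zeta)\to\infty .
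\end{equation}
We consider the $\C^2$-valued functions
$$
h_n(\zeta)=\bU(\sigma\zeta,g_n\zeta)-a,\qquad \Psi_n(\zeta)=(1-|\sigma\zeta|^2)\,(\partial_z\bU)(\sigma\zeta,g_n\zeta).
$$
The first is antiholomorphic in $\D$. The second is bounded uniformly in $n$, by (\ref{lip}).

{\it Step 1. For large $n$ the function $h_n$ extends continuously to $\overline\Omega$, and $h_n\to0$ uniformly on $\overline\Omega$.} Since $u_j\circ\sigma=-u_j$, uniqueness of the extension gives $\bU(\sigma\zeta,\sigma z)=-\bU(z,\zeta)$. Thus $\bU(\sigma\zeta,0)=-\bU(\sigma^{-1}0,\zeta)$, while $\bU(0,g_n\zeta)=\bU(g_n^{-1}0,\zeta)$. Applying the definition of $\bK$ three times, we obtain
$$
h_n(\zeta)=\bK(\sigma\zeta,g_n\zeta)+\bK(g_n^{-1}0,\zeta)-\bK(\sigma^{-1}0,\zeta)+b_n
$$
with constants $b_n\in\C^2$. By Lemma~\ref{ext} the first three terms are continuous and converge uniformly on $\overline\Omega$. By (\ref{split}), $h_n(\zeta)\to\bF(\sigma\zeta,\zeta)=0$ at each point of $\Omega$. The claim follows.

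{\it Step 2. There is $\delta>0$ with the following property. For all large $n$ and all $\zeta_0\in\Omega_0$, there is a hyperbolic circle $S$ with centre $\zeta_0$ and radius in $[1,2]$ such that}
\begin{equation}\label{circle}
\min_S|\Psi_{n,1}|\ge\delta,\qquad \max_S|\det(v,\Psi_n)|\ge\delta|v|\ \ {\rm for\ all}\ v\in\C^2 .
\end{equation}
Otherwise the property fails along a subsequence, with centres $\zeta_n$ and constants $\delta_n\to0$. We may choose $\gamma_n\in\Gamma$ with $\gamma_n\sigma\zeta_n\to p\in\D$. By (\ref{far}) we may also assume that $\gamma_ng_n\zeta\to\omega\in\partial\D$ uniformly for $d(\zeta,\zeta_n)\le2$. In the variable $z=\gamma_n\sigma\zeta$, and up to scalar factors of modulus one, $\Psi_n$ then converges to $(1-|z|^2)\bA'_\omega(z)$ uniformly for $d(z,p)\le2$. Choose a circle with centre $p$ and radius in $[1,2]$ which avoids the zeros of $A'_{1,\omega}$. For $v\ne0$, the holomorphic function $\det(v,\bA'_\omega)$ does not vanish identically on this circle, by Lemma~\ref{bdry} (i) applied to $v_1u_2-v_2u_1$. By compactness of the unit sphere of $\C^2$, the corresponding circles around $\zeta_n$ satisfy (\ref{circle}) with a fixed $\delta>0$ for large $n$. This is a contradiction.

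{\it Step 3. Continuation of $\cC_n$ along chains of circles.} For $\zeta\in\Omega$ write $z=(t+\sigma\zeta)/(1+t\,\overline{\sigma\zeta})$. By (\ref{lip}) and Cauchy's estimates,
\begin{equation}\label{taylor}
\bU(z,g_n\zeta)-a=h_n(\zeta)+t\,\Psi_n(\zeta)+O(|t|^2),\qquad |t|\le1/2,
\end{equation}
uniformly in $n$ and $\zeta$. Let $G_n=\{\zeta\in\Omega:|\Psi_{n,1}(\zeta)|>\delta/2\}$. By Step 1 and Rouch\'e's Theorem there is $r>0$ such that, for large $n$ and all $\zeta\in G_n$, the first component of (\ref{taylor}) has exactly one zero in $|t|<r$. This zero is simple and satisfies $|t|\le C|h_n(\zeta)|$. Call $\phi_n(\zeta)$ the corresponding value of $z$. The map $\phi_n$ is antiholomorphic, and its graph consists of smooth points of the curve
$$
X_n=\{(z,\zeta):\ U_1(z,g_n\zeta)=a_1\}.
$$
Hence, over each connected component of $G_n$, the graph lies in a single irreducible component of $X_n$ and meets no other. Note that $\cC_n$ is an irreducible component of $X_n$.

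Let $G_n^0$ be the component of $G_n$ which contains the circle given by Step 2 for the centre $0$. We claim that the graph of $\phi_n$ over $G_n^0$ lies in $\cC_n$ for large $n$. Indeed, $\cC_n\to\cD$ and $\cD$ contains the graph of $\sigma$. So for $\zeta$ on that circle, $\cC_n$ contains a point $(z',\zeta')$ at distance $o(1)$ from $(\sigma\zeta,\zeta)$. The functions $\Psi_n$ converge locally uniformly, so $\zeta'\in G_n^0$ for large $n$. By uniqueness of the zero, $z'=\phi_n(\zeta')$, and the claim follows.

Therefore both components of (\ref{taylor}) vanish at $z=\phi_n(\zeta)$ when $\zeta\in G_n^0$. Taking the determinant with $\Psi_n$ we get
\begin{equation}\label{quad}
|\det(h_n,\Psi_n)|\le C|h_n|^2\quad{\rm in}\ G_n^0,
\end{equation}
with $C$ independent of $n$. Now let $\omega\in I$. On the ray from $0$ to $\omega$ take the points at distances $0,\frac32,3,\frac92,\dots$ from $0$, and the circles given by Step 2 around them. Consecutive circles intersect, since their radii lie in $[1,2]$. Hence all these circles lie in $G_n^0$. They converge to $\omega$ in $\overline\D$, so (\ref{quad}) and (\ref{circle}) with $v=h_n(\omega)$ give
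$$
\delta|h_n(\omega)|\le C|h_n(\omega)|^2 .
$$

By Step 1, for large $n$ this forces $h_n=0$ on $I$. Since $h_n$ is antiholomorphic, it vanishes identically. Thus $\phi_n=\sigma$ on $G_n^0$, and the irreducible curve $\cC_n$ is the graph of $\sigma$.\hfill $\Box$\\

{\bf Proof of Theorem~\ref{main}:}\quad The analytic set $\{\bU=a\}$ has dimension at most one, so it is a locally finite union of points and irreducible curves. By Lemma~\ref{rigid}, each curve is the graph of an orientation-reversing isometry $\tau$ under which $u_1$ and $u_2$ are odd. The preimage of $Z$ in $\D$ is the intersection of $\{\bU=a\}$ with the diagonal $z=\zeta$. The graph of $\tau$ meets the diagonal at the fixed points of $\tau$. If there are any, then $\tau$ is a reflection, its fixed points form a mirror of $u_1$ and $u_2$, and $a=0$. Since $M$ is compact, a locally finite $\Gamma$-invariant family of points and geodesic lines projects to finitely many points and closed geodesics.\hfill $\Box$\\

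{\bf Proof of Corollary~\ref{pers}:}\quad Clearly (ii) implies (i). Assume (i), and call the eigenfunctions $u_1,u_2$. Let $\hat\Gamma$ be the group of all isometries $g$ with $u_1\circ g=\epsilon(g)u_1$ for some sign $\epsilon(g)$. This is a closed group. Its Lie algebra is invariant under the adjoint action of $\Gamma$, which is irreducible, and it is not the whole of $\mathfrak{sl}_2(\R)$ because $u_1$ is not constant. Hence $\hat\Gamma$ is discrete. Since $S$ has no isolated points, it is contained in the geodesics of Theorem~\ref{main}, and (iii) follows.

Assume (iii). The functions $v$ with $v\circ g=\epsilon(g)v$ for all $g\in\hat\Gamma$ form an infinite-dimensional closed subspace of $L^2(M)$, invariant under the resolvent of $\Delta$. This subspace has a basis of eigenfunctions, and they all vanish on $S$.\hfill $\Box$

\section{Overdetermined problems}

In this section we perturb the mass of $M$. Let $\Sigma$ be either a compact $C^1$ arc in $M$, with arc length measure $\nu$, or the whole of $M$, with $\nu$ equal to the area measure $dA$. For a real function $\rho\in C(\Sigma)$ of small norm we consider the problem
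\begin{equation}\label{mass}
\int_M\nabla u\cdot\nabla\varphi\,dA=\lambda\, b_\rho(u,\varphi),\quad{\rm for\ all}\ \varphi\in W^{1,2}(M),
\end{equation}
where
$$
b_\rho(u,\varphi)=\int_Mu\varphi\,dA+\int_\Sigma u\varphi\rho\,d\nu .
$$
If $\Sigma$ is an arc, (\ref{mass}) contains a transmission condition of Steklov type along $\Sigma$. If $\Sigma=M$, it is problem (\ref{classic}) for the hyperbolic metric multiplied by $1+\rho$.

Let $F$ be the set of the indexes of a positive eigenvalue $\lambda_F$ of (\ref{classic}), and let $\{u_l\}_{l\in F}$ be an $L^2(M)$-orthonormal basis of its eigenspace. For small $\rho$, problem (\ref{mass}) has $|F|$ eigenvalues near $\lambda_F$. As in \cite{lam,lala}, we denote by $\Lambda_{F,h}[\rho]$, $h=1,\dots,|F|$, their elementary symmetric functions.

\begin{lem}\label{sym}
The eigenvalues of (\ref{mass}) near $\lambda_F$ are those of a symmetric matrix $L[\rho]$, which is real-analytic in $\rho$ near $0$ and satisfies $L[0]=\lambda_F\,{\rm Id}$ and
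\begin{equation}\label{dL}
{\rm d}L_{ij}(0)[\rho]=-\lambda_F\int_\Sigma u_iu_j\rho\,d\nu,\qquad i,j\in F.
\end{equation}
In particular, the functions $\Lambda_{F,h}$ are real-analytic near $0$, and
\begin{equation}\label{had}
{\rm d}\Lambda_{F,h}(0)[\rho]=-\lambda_F^h\binom{|F|-1}{h-1}\int_\Sigma\sum_{l\in F}u_l^2\,\rho\,d\nu .
\end{equation}
\end{lem}

{\bf Proof.} Let $Q(u,\varphi)$ be the left-hand side of (\ref{mass}). For small $\rho$, the form $Q+b_\rho$ is an equivalent scalar product in $W^{1,2}(M)$. The operator representing $b_\rho$ with respect to it is compact, self-adjoint and analytic in $\rho$, and its non-zero eigenvalues are the numbers $(1+\lambda)^{-1}$. We apply to the functions $u_l$ its Riesz projection around $(1+\lambda_F)^{-1}$, and then orthonormalize with respect to $b_\rho$. This gives an analytic basis $u_l[\rho]$ of the sum of the perturbed eigenspaces. Set $L_{ij}[\rho]=Q(u_i[\rho],u_j[\rho])$. Then
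$$
L_{ij}[\rho]-\lambda_F\delta_{ij}=(Q-\lambda_Fb_\rho)(u_i[\rho],u_j[\rho]),
$$
and (\ref{dL}) follows because $(Q-\lambda_Fb_0)(u_l,\cdot)=0$. Finally, $\Lambda_{F,h}$ is the sum of the principal minors of $L$ of order $h$, which gives (\ref{had}).\hfill $\Box$\\

We say that $\rho=0$ is {\it critical} for $\Lambda_{F,h}$ if ${\rm d}\Lambda_{F,h}(0)=0$. If $\Sigma=M$, we say that it is {\it critical with area constraint} if ${\rm d}\Lambda_{F,h}(0)$ vanishes on the functions with zero mean. By (\ref{had}), these conditions amount to the overdetermined systems obtained by adding to the equations $-\Delta u_l=\lambda_Fu_l$, $l\in F$, the conditions
$$
{\rm (P1)}\ \ \sum_{l\in F}u_l^2=0\ \ {\rm on}\ \Sigma,\qquad\qquad{\rm (P2)}\ \ \sum_{l\in F}u_l^2={\rm const}\ \ {\rm in}\ M,
$$
respectively. On a homogeneous surface (P2) always holds, by the invariance argument used for balls in \cite{lam}. A hyperbolic surface is only locally homogeneous, and its eigenfunctions satisfy no polynomial relations beyond those generated by linear ones.

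\begin{thm}\label{alg}
If $v_1,\dots,v_m\in\cE$ are linearly independent, then they are algebraically independent over $\C$.
\end{thm}

{\bf Proof.} Let $\mathbf V$, $\mathbf P$ and $\mathbf c$ be the $\C^m$-valued versions of $U$, $P$ and $c_u$. By Lemma~\ref{periods} the vectors $\mathbf c(\gamma)$ span $\C^m$. Choose a basis $\mathbf c(\gamma_1),\dots,\mathbf c(\gamma_m)$. After conjugating each $\gamma_i$, we may assume that the $2m$ fixed points are distinct. Given positive integers $k_1,\dots,k_m$, let $g_n=\gamma_1^{k_1n}\cdots\gamma_m^{k_mn}$. By downward induction on $i$, $\gamma_i^{k_in}\cdots\gamma_m^{k_mn}0\to\gamma_i^+$. Hence the terms involving $K$ stay bounded when we apply (\ref{cocycle}) repeatedly to $g_n$, and
$$
\frac{\mathbf V(0,g_n0)}{n}=\sum_{i=1}^m\frac{\mathbf P(\gamma_i^{k_in})}{n}+O(1/n)\ \to\ \sum_{i=1}^mk_i\,\mathbf c(\gamma_i).
$$
Suppose that $R(v_1,\dots,v_m)=0$ for a non-zero polynomial $R$. Then $R(\mathbf V)=0$ in $\D^2$ by uniqueness of the extension. Thus the homogeneous part of $R$ of highest degree vanishes at all the points $\sum_ik_i\mathbf c(\gamma_i)$. These points are Zariski dense in $\C^m$, which is a contradiction.\hfill $\Box$\\

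\begin{thm}\label{ov}
Let $M$ be a closed hyperbolic surface.
\begin{itemize}
\item[(i)] Let $\Sigma$ be an arc which is not contained in a finite union of closed geodesics. Then $\rho=0$ is critical for the functions $\Lambda_{F,h}$ for at most one set $F$, and in that case $|F|=1$.
\item[(ii)] Let $\Sigma=M$. For every $F$, the differential ${\rm d}L(0)$ maps the smooth functions with zero mean onto the space of all real symmetric matrices. In particular, $\rho=0$ is not critical with area constraint for any $\Lambda_{F,h}$.
\item[(iii)] For every $j\ge1$, the hyperbolic metric is neither a local maximum nor a local minimum of $\lambda_j$ among the conformal metrics with the same area.
\end{itemize}
\end{thm}

{\bf Proof.} Condition (P1) says that the whole eigenspace vanishes on $\Sigma$, so (i) follows from Theorem~\ref{main}. If the map in (ii) were not onto, by (\ref{dL}) there would be a non-zero symmetric matrix $(s_{ij})$ such that $\sum_{i,j}s_{ij}u_iu_j$ is constant. This contradicts Theorem~\ref{alg}. By (ii) and the Implicit Function Theorem, for all small real $t$ there is a smooth function $\rho_t$ with zero mean such that $L[\rho_t]=(\lambda_F+t)\,{\rm Id}$, and $\rho_t\to0$ smoothly as $t\to0$. This proves (iii).\hfill $\Box$\\

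Statement (ii) implies that the strong Arnold hypothesis of Colin de Verdi\`ere~\cite{cdv} holds, within the conformal class, for every positive eigenvalue of every closed hyperbolic surface. Greilhuber and Kepplinger~\cite{grke} proved this hypothesis outside a set of metrics of infinite codimension, which does not decide the case of any given metric. For the role of (P2) in the theory of extremal metrics we refer to El Soufi and Ilias~\cite{elil}. Bryant~\cite{bry} excluded, even locally, those solutions of (P2) which define a homothetic minimal immersion into a sphere.

Our proof of Theorem~\ref{main} uses the compactness of $M$ and is not quantitative. We leave open whether the theorem extends to Maass cusp forms on non-compact surfaces of finite area, and whether the number of isolated common zeros can be bounded in terms of the two eigenvalues.

\begin{thebibliography}{99}
\small

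\bibitem{bere} J. Bernstein and A. Reznikov, Analytic continuation of representations and estimates of automorphic forms, {\it Ann. of Math.} 150 (1999), 329--352.

\bibitem{boru} J. Bourgain and Z. Rudnick, On the nodal sets of toral eigenfunctions, {\it Invent. Math.} 185 (2011), 199--237.

\bibitem{bry} R.L. Bryant, Minimal surfaces of constant curvature in $S^n$, {\it Trans. Amer. Math. Soc.} 290 (1985), 259--271.

\bibitem{chi} E.M. Chirka, {\it Complex analytic sets}, Kluwer, Dordrecht, 1989.

\bibitem{cdv} Y. Colin de Verdi\`ere, Sur une hypoth\`ese de transversalit\'e d'Arnold, {\it Comment. Math. Helv.} 63 (1988), 184--193.

\bibitem{elil} A. El Soufi and S. Ilias, Laplacian eigenvalue functionals and metric deformations on compact manifolds, {\it J. Geom. Phys.} 58 (2008), 89--104.

\bibitem{grs} A. Ghosh, A. Reznikov and P. Sarnak, Nodal domains of Maass forms I, {\it Geom. Funct. Anal.} 23 (2013), 1515--1568.

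\bibitem{grke} J. Greilhuber and W. Kepplinger, On Arnold's transversality conjecture for the Laplace--Beltrami operator, arXiv:2312.16939.

\bibitem{jung} J. Jung, Sharp bounds for the intersection of nodal lines with certain curves, {\it J. Eur. Math. Soc.} 16 (2014), 273--288.

\bibitem{kro} B. Kr\"otz, Crown theory for the upper halfplane, arXiv:0705.1243.

\bibitem{lam} P.D. Lamberti, Steklov-type eigenvalues associated with best Sobolev trace constants: domain perturbation and overdetermined systems, arXiv preprint, 2011.

\bibitem{lala} P.D. Lamberti and M. Lanza de Cristoforis, A real analyticity result for symmetric functions of the eigenvalues of a domain dependent Dirichlet problem for the Laplace operator, {\it J. Nonlinear Convex Anal.} 5 (2004), 19--42.

\bibitem{leza} J. Lewis and D. Zagier, Period functions for Maass wave forms. I, {\it Ann. of Math.} 153 (2001), 191--258.

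\bibitem{otal} J.-P. Otal, Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative, {\it Rev. Mat. Iberoamericana} 8 (1992), 441--456.

\bibitem{toze1} J.A. Toth and S. Zelditch, Quantum ergodic restriction theorems: manifolds without boundary, {\it Geom. Funct. Anal.} 23 (2013), 715--775.

\bibitem{toze2} J.A. Toth and S. Zelditch, Nodal intersections and geometric control, {\it J. Differential Geom.} 117 (2021), 345--393.

\end{thebibliography}

\end{document}
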